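# Dynamic Spanners with Optimal Stretch against an Adaptive Adversary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We maintain a $(2k-1)$-spanner with $\tilde O(n^{1+1/k})$ edges in a fully dynamic graph, in $\tilde O(n^{1/k})$ worst-case time per update. The algorithm is randomized and withstands an adversary that sees its entire state. For general $k$, the best previous stretch with size $n^{1+O(1/k)}$ and update time $n^{O(1/k)}$ against such an adversary was $2^{O(k^6)}$, due to Chuzhoy and Parter. We also improve their theorem deterministically: with update time $n^{O(\delta)}$, the stretch drops from $k^{19}2^{O(1/\delta^6)}$ to $k\,(1/\delta)^{O(1/\delta)}$.

## 1. Introduction

A subgraph $H\subseteq G$ is a *$\beta$-spanner* if $\mathrm{dist}_H(u,v)\le\beta\,\mathrm{dist}_G(u,v)$ for all $u,v$. Every $n$-vertex graph has a $(2k-1)$-spanner with $O(n^{1+1/k})$ edges, and this is optimal under Erdős's girth conjecture [1].

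We maintain a spanner of a simple unweighted graph that starts empty and undergoes edge insertions and deletions. The adversary is *adaptive*: it sees the algorithm's state, including all past random bits. The *recourse* is the number of changes to $H$ per update.

Throughout, $n$ is large, $1\le k\le\log n$, and $\tilde O$ hides a fixed power of $\log n$. "With high probability" (whp) means with probability at least $1-n^{-c}$ for any desired constant $c$.

### Previous work

Against an oblivious adversary, stretch $2k-1$ and size $\tilde O(n^{1+1/k})$ are achievable in polylogarithmic amortized time [3]. The table lists the best adaptive results known to me, followed by the new ones. Bounds are worst-case unless marked amortized.

| Source | Stretch | Size | Update time | Type |
|---|---|---|---|---|
| Bernstein et al. [5] | $\mathrm{polylog}\,n$ | $\tilde O(n)$ | $\tilde O(1)$ amortized | rand. |
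| Bhattacharya et al. [6] | $3$ | $O(n^{3/2})$ | $\tilde O(\sqrt n)$ | det. |
| Bhattacharya et al. [6] | $2k-1$ | $O(n^{1+1/k}\log n)$ | $\mathrm{poly}(n)$ | det. |
| Chuzhoy–Parter [8] | $k^{19}2^{O(1/\delta^6)}$ | $n^{1+O(1/k)}$ | $n^{O(\delta)}$ | det. |
| **Theorem 1** | $2k-1$ | $\tilde O(n^{1+1/k})$ | $\tilde O(n^{1/k})$ | rand. |
| **Theorem 2(a)** | $k(1/\delta)^{O(1/\delta)}$ | $O(n^{1+1/k}\log n)$ | $n^{O(\delta)}$ | det. |

The result of [8] requires $512\le k\le(\log n)^{1/49}$ and $1/k\le\delta\le1/400$, and has recourse $n^{O(1/k)}$. The framework of [5] has recently been de-amortized and sharpened for spectral sparsifiers (see [13]). It rests on expander decomposition and does not give sublogarithmic stretch.

### Results

Following [7], $H$ is an *$f$-faulty-degree ($f$-FD) $\beta$-spanner* if $H\setminus F$ is a $\beta$-spanner of $G\setminus F$ for every edge set $F$ of maximum degree at most $f$. In particular, it is a $\beta$-spanner.

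**Theorem 1.** Let $1\le f\le n$. There is a randomized algorithm that maintains $H\subseteq G$ with worst-case update time and recourse $\tilde O((n/f)^{1/k})$. Against an adaptive adversary, after any given update, whp $H$ is an $f$-FD $(2k-1)$-spanner of $G$ with $\tilde O(f^{1-1/k}n^{1+1/k})$ edges.

The table shows the case $f=1$. Taking $k=\lceil\log n/\log\log n\rceil$ gives sublogarithmic stretch, size $\tilde O(n)$ and polylogarithmic worst-case update time.

For general $f$ and constant $k$, the size is optimal up to logarithmic factors under the girth conjecture [7]. The proof also constructs such a spanner of a static $m$-edge graph in $\tilde O(m)$ time, where [7] gave polynomial time.

**Theorem 2.** There are deterministic algorithms with worst-case update time $n^{O(\delta)}$ that maintain the following spanners.

- **(a)** For $1/\sqrt{\log n}\le\delta\le1/2$: stretch $k(1/\delta)^{O(1/\delta)}$ and size $O(n^{1+1/k}\log n)$.
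- **(b)** For constant $\delta\in(0,1)$ and $k\ge1/\delta$: stretch $O(k^2)$, size $\tilde O(n^{1+1/k})$ and worst-case recourse $\tilde O(n^{1/k})$.

At $\delta=1/k$, part (a) lowers the stretch of [8] from $2^{O(k^6)}$ to $k^{O(k)}$. At constant $\delta$, part (b) lowers it from $O(k^{19})$ to $O(k^2)$. In both cases the size, time and recourse bounds are at least as good as in [8].

Both theorems extend to edge lengths in $[1,W]$ by running one instance per length class $[(1+\xi)^i,(1+\xi)^{i+1})$, for $0<\xi\le1$. This multiplies the stretch by $1+\xi$ and the size by $O(1+\xi^{-1}\log W)$.

**Limitations.** Theorem 1 is Monte Carlo; I do not obtain stretch $2k-1$ deterministically. In Theorem 2(a) the recourse is bounded only by the update time. None of the algorithms maintains the router decomposition of [8]. Only Theorem 2(b) uses a substantial outside result, which is stated in Section 5.3.

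### Idea of Theorem 1

For each of $k$ levels, each vertex randomly partitions its edges into small blocks and keeps one block in the spanner. The adversary can force vertices to switch blocks, so the kept edges are far from a random sample.

Section 3 shows that choosing the blocks is essentially no stronger than deleting $O(k\log n)$ edges per vertex and level from a truly random sample. A clustering test identifies edges that a random sample spans even after such deletions. A deterministic token process then decides when to switch blocks and which edges to re-insert.

## 2. Reduction to deletions

Fix the target stretch $\beta$. An edge set $J$ *serves* an edge $e=uv$ if it contains a $u$–$v$ path of length at most $\beta$. For Theorem 1 we require such a path in $J\setminus F$ for every $F\not\ni e$ of maximum degree at most $f$.

Every edge serves itself, and serving is preserved when $J$ grows. A subgraph that serves all edges of $G$ is a spanner of the required kind.

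**Definition.** An *$(s,P,U)$-structure* is built in time $P|E|$ on a simple graph with edge set $E$, and then handles deletions.

- It maintains an *output* $J\subseteq E$ with $|J|\le s$.
- Each deletion takes time at most $U$. During this time the structure may change $J$ and may *release* edges of $E$.
- Every edge of $E$ that is neither deleted nor released is served by the undeleted edges of $J$.

A randomized structure uses random bits only while being built. Its time bounds must always hold. Whp, its other guarantees must hold for all deletion sequences simultaneously.

**Lemma 3.** An $(s,P,U)$-structure yields a fully dynamic spanner against an adaptive adversary, with size $O((s+U)\log n)$, worst-case recourse $\tilde O(U)$ and worst-case update time $\tilde O(PU)$.

*Proof.* We use the logarithmic method with background rebuilding [11]. Each update is one step, and each insertion creates a new edge object. An edge is *requested* when it is inserted and whenever a structure releases it. In addition, we visit one vertex pair per step in cyclic order and request its edge, if there is one. So every present edge has been requested within the last $n^2$ steps.

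For $0\le j\le\lceil2\log n\rceil$ and each interval $I=(t-2^j,t]$ with $2^j\mid t$, let $E_I$ consist of the edges requested during $I$ and present at time $t$. It is a simple graph. Starting after step $t$, do the following, spreading the work of each stage evenly.

1. For $2^j$ steps, collect $E_I$ and build a structure on it.
2. For $2^j$ steps, add its output to $H$.
3. For $2^j$ steps, replay the updates made since time $t$, three per step. Pass deletions of edges of $E_I$ to the structure.
4. From time $t+3\cdot2^j$ through $t+7\cdot2^j$ the structure is *active*: it is up to date and processes deletions immediately.
5. For $2^j$ steps, remove its output from $H$.

We also keep in $H$ all edges requested in the last three steps. Membership in $H$ is managed by reference counts, and deleted edges are excluded immediately.

At any time there are $O(\log n)$ structures. Hence there are $O(U\log n)$ requests per step, and $|E_I|=O(2^jU\log n)$. The bounds on size, recourse and time follow.

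Let $e$ be a present edge, last requested at time $t_0$. If $t_0$ is one of the last three steps, then $e\in H$. Otherwise, let $t_j$ be the right end of the interval of length $2^j$ containing $t_0$. Since $t_{j+1}\le t_j+2^j$, we have
$$t_{j+1}+3\cdot2^{j+1}\le t_j+7\cdot2^j.$$
The active periods of these structures therefore cover $[t_0+3,t_0+n^2]$, so one of them is active now. It contains $e$. It has not released $e$, since that would be a later request. Hence it serves $e$.

Finally, $E_I$ is fixed before its structure draws any random bits. The structure's guarantee therefore holds whp whatever the adversary does. ∎

## 3. Adversarial selection versus few deletions

Let $\mu_p$ be the distribution of a random subset of a finite set that contains each element independently with probability $p$. A family $\mathcal B$ is *down-closed* if it is closed under taking subsets. Write
$$\mathrm{del}(X,\mathcal B)=\min\{|F|:X\setminus F\in\mathcal B\}.$$

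The next lemma is a one-sided concentration inequality of Talagrand's type [14], proved by his induction method.

**Lemma 4.** Let $\mathcal B$ be nonempty and down-closed, let $\lambda\ge1$, and let $q=\lambda p<1$. Then
$$\mathbb E_{X\sim\mu_p}\,\lambda^{\mathrm{del}(X,\mathcal B)}\le 1/\mu_q(\mathcal B).$$

*Proof.* Induct on the ground set; the empty case is trivial. Fix an element $z$. On the other elements, define $\mathcal B_0=\{B:B\in\mathcal B\}$ and $\mathcal B_1=\{B:B\cup\{z\}\in\mathcal B\}\subseteq\mathcal B_0$. Put $b_0=\mu_q(\mathcal B_0)>0$ and $r=\mu_q(\mathcal B_1)/b_0\in[0,1]$. Then $\mu_q(\mathcal B)=b_0(1-q(1-r))$.

If $z\in X$, we may either keep $z$ or delete it. By induction, the expectation is at most
$$\frac{1-p+p\min(1/r,\lambda)}{b_0},$$
where $1/0=\infty$. Considering $r\ge1/\lambda$ and $r<1/\lambda$ separately gives $\min(1/r,\lambda)\le1+\lambda(1-r)$. So the expectation is at most $(1+q(1-r))/b_0\le1/\mu_q(\mathcal B)$. ∎

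Let $\Omega_1,\dots,\Omega_M$ be disjoint finite sets. Partition each into $Q\ge2$ *blocks* by assigning every element an independent uniform block number. A *selection* is a union of one block from each $\Omega_j$.

**Lemma 5 (selection lemma).** Let $\mathcal B$ be a down-closed family on $\bigcup_j\Omega_j$. Let $\lambda>1$, $g\ge0$ and $X\sim\mu_{1/(\lambda Q)}$. Then
$$\Pr[\text{some selection is in }\mathcal B]\le\Pr\big[\exists F:\ X\setminus F\in\mathcal B,\ |F\cap\Omega_j|\le g\ \ \forall j\big]+MQ\lambda^{-g/2}.$$

*Proof.* Take $X$ independent of the partitions. Let $\mathcal P_j$ be the set of blocks of $\Omega_j$, and let $\mathcal X_j=\{(X\cap\Omega_j)\setminus F:|F|\le g\}$. Let $\mathcal E_j$ be the event that one can choose a member of each of
$$\mathcal X_1,\dots,\mathcal X_j,\ \mathcal P_{j+1},\dots,\mathcal P_M$$
so that their union is in $\mathcal B$. With $\eta=\lambda^{-g/2}$, it suffices to prove $\Pr[\mathcal E_{j-1}]\le\Pr[\mathcal E_j]+Q\eta$ for each $j$.

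Condition on all randomness outside $\Omega_j$. Let $\mathcal B'$ consist of the subsets of $\Omega_j$ that can be completed to a member of $\mathcal B$ by allowed choices at the other indices. This family is fixed and down-closed. The event $\mathcal E_{j-1}$ says that some block of $\Omega_j$ lies in $\mathcal B'$. The event $\mathcal E_j$ says that $\mathrm{del}(X\cap\Omega_j,\mathcal B')\le g$.

Each block has distribution $\mu_{1/Q}$. If $\mu_{1/Q}(\mathcal B')\le\eta$, then $\mathcal E_{j-1}$ has probability at most $Q\eta$. Otherwise, by Lemma 4 and Markov's inequality, $\mathcal E_j$ fails with probability at most $\lambda^{-g}/\eta=\eta$. The inequality holds in both cases. ∎

## 4. Proof of Theorem 1

Let $C$ be a sufficiently large constant, and set
$$\rho=\lceil(136kn/f)^{1/k}\rceil,\qquad\lambda=1+\frac1k,\qquad\tau=\frac1{128k^2\rho},\qquad\varepsilon=\frac{\tau}{200k^2},$$
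$$K=\lceil144k/\varepsilon\rceil,\qquad g=\lceil Ck\log n\rceil,\qquad b=2(f+g)K,\qquad d=b/\lambda .$$
Then $\rho=O((n/f)^{1/k})$, $K=\tilde O(\rho)$ and $b=\tilde O(f\rho)$. We will use
$$d\ge(f+g)K,\qquad K\ge1/\tau\ge k^2 .$$

By Lemma 3, it suffices to construct an $(\tilde O(f\rho n),\tilde O(1),\tilde O(\rho))$-structure. We build it in *rounds*. A round on $m\ge8knb$ edges takes responsibility for at least $m/(4k)$ of them and passes the others to the next round. Sections 4.1–4.4 describe one round.

### 4.1 Arcs and damage

Let $Q=\lfloor m/(4knb)\rfloor\ge2$ and $\Delta=Qb$, so that $m/(8kn)\le\Delta\le m/(4kn)$. Split each vertex into *nodes* of degree exactly $\Delta$ and at most one node of smaller degree. The split graph is simple, and its paths map to walks in the original graph. Its number of nodes $N$ satisfies
$$8kn\le N\le17kn,\qquad 2m\le N\Delta\le3m .$$

Each edge $xy$ gives $2k$ *arcs*, namely $(x,y,i)$ and $(y,x,i)$ for each *level* $i=1,\dots,k$. Let $\Omega(x,i)$ be the set of arcs $(x,\cdot,i)$. For a set $Y$ of arcs, write $Y(x,i)=Y\cap\Omega(x,i)$.

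For sets of arcs $Y$ and $F$, define the *damage* by $D_{Y,F}(x,0)=0$ and
$$D_{Y,F}(x,i)=\frac1d\sum_{a=(x,y,i)\in Y}\begin{cases}1&\text{if }a\in F,\\ D_{Y,F}(y,i-1)&\text{if }a\notin F.\end{cases}$$
If every $Y(x,i)$ had size $d$, this would be the probability that a random walk descending through the levels hits $F$.

Call $Y$ *$\gamma$-fragile* for an edge $uv$ if there is a set $F$ of arcs such that:

- $D_{Y,F}(u,i)\le\gamma$ and $D_{Y,F}(v,i)\le\gamma$ for all $i$; and
- the edges underlying $Y\setminus F$ contain no $u$–$v$ path of length at most $2k-1$.

For fixed $F$, damage is nondecreasing in $Y$. So the $\gamma$-fragile sets form a down-closed family.

### 4.2 A test for robustly spanned edges

The following *trial* is a variant of Baswana–Sen clustering [4]. The rate $(n/f)^{1/k}$ is as in Parter's fault-tolerant construction [12].

Sample a set $X$ of arcs, including each independently with probability $d/\Delta=1/(\lambda Q)$. Let $S_0$ be the set of all nodes, and give each node itself as its level-$0$ *label*. An arc $(x,y,i)$ *carries* the level-$(i-1)$ label of $y$, if $y$ has one. Put $\rho_1=f\rho$ and $\rho_i=\rho$ for $i\ge2$. For $i=1,\dots,k$:

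1. Form $S_i$ by keeping each element of $S_{i-1}$ independently with probability $1/\rho_i$.
2. For each node $x$, let $A$ be the set of arcs of $X(x,i)$ that carry a label in $S_i$. The node *picks* at most one arc of $A$, each with probability $1/\max(|A|,d/\rho_i)$.
3. The label carried by the picked arc becomes the level-$i$ label of $x$. If no arc is picked, $x$ has no level-$i$ label.

Following picked arcs from a node with a level-$i$ label gives a walk of length $i$ in $X$ that ends at the label. Call this walk the node's level-$i$ *trace*.

An arc of $\Omega(x,i)$, whether or not it is in $X$, is *heavy* if it carries a label that is carried by at least $\tau\Delta$ arcs of $\Omega(x,i)$. The trial *accepts* an edge if one of its arcs is heavy. A trial takes $\tilde O(m)$ time. Let $\pi_e$ be the probability that it accepts $e$.

**Lemma 6.** $\sum_e\pi_e\ge m/(2k)$.

*Proof.* Condition on all randomness of levels below $i$, and fix a node $x$. Consider the arcs of $\Omega(x,i)$ that carry a label but are not heavy. Suppose $\nu_w\Delta$ of them carry $w$, and put $\theta=\sum_w\nu_w\le1$. Let $Z$ be $\rho_i/d$ times the number of these arcs that lie in $A$. Thus
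$$Z=\sum_w\frac{\rho_i}{d}\,\mathbf 1[w\in S_i]\cdot\mathrm{Bin}(\nu_w\Delta,\,d/\Delta),$$
with all the variables independent. Hence $\mathbb EZ=\theta$, and
$$\mathrm{Var}\,Z\le\sum_w\frac{\rho_i}{d^2}\big(d\nu_w+d^2\nu_w^2\big)\le\frac{\rho_i}d+\rho_i\max_w\nu_w .$$

Both terms are at most $\rho\tau$. For the first, $\rho_i/d\le\rho/K\le\rho\tau$. For the second, if $i\ge2$ then $\rho_i=\rho$ and $\nu_w<\tau$. If $i=1$, simplicity of the graph gives $\nu_w\le1/\Delta\le1/d$.

So $\mathrm{Var}\,Z\le1/(64k^2)$, and $x$ receives a level-$i$ label with probability
$$\mathbb E\min(1,\rho_i|A|/d)\ge\mathbb E\min(\theta,Z)\ge\theta-\mathbb E|Z-\theta|\ge\theta-\frac1{8k}.$$

Let $L_i$ be the expected number of nodes with a level-$i$ label, and let $h_i$ be the expected number of heavy level-$i$ arcs. At most $n$ nodes have degree below $\Delta$. So in expectation at least $\Delta(L_{i-1}-n)$ level-$i$ arcs carry a label. Summing over $x$ gives
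$$L_i\ge L_{i-1}-n-\frac{h_i}\Delta-\frac N{8k}\ge L_{i-1}-\frac{h_i}\Delta-\frac N{4k}.$$

We have $L_0=N$. Also $\Pr[S_k\ne\emptyset]\le N/(f\rho^k)\le1/8$, so $L_k\le N/8$. Therefore $\sum_ih_i\ge\frac58N\Delta\ge m$. Each edge has $2k$ arcs, and the lemma follows. ∎

**Lemma 7.** For every edge $e$, $\Pr[X\text{ is not }\varepsilon\text{-fragile for }e]\ge\pi_e-\frac1{32k}$.

*Proof.* Let $\mathcal G$ be the event that, for all $(x,i)$, every label carried by at least $\tau\Delta$ arcs of $\Omega(x,i)$ is carried by at least $\tau d/2$ arcs of $X(x,i)$. The level-$(i-1)$ labels are independent of $X(x,i)$, and $\tau d\ge g$. By Chernoff's bound, $\mathcal G$ holds whp.

Fix an outcome $X$ that is $\varepsilon$-fragile for $e=uv$, and fix a witness $F$. Probabilities now refer to the trial's remaining randomness. Let $I(x,i)$ indicate that $x$ has a level-$i$ label and its trace meets $F$. For $a=(x,y,i)$, put $J(a)=1$ if $a\in F$, and $J(a)=I(y,i-1)$ otherwise. Define
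$$R(x,i)=\frac1d\sum_{a\in X(x,i)}J(a).$$

Given the lower levels, $x$ picks any particular arc with probability at most $(1/\rho_i)(\rho_i/d)=1/d$. By induction on $i$,
$$\mathbb E\,I(x,i)\le\mathbb E\,R(x,i)\le D_{X,F}(x,i).$$

Suppose that $\mathcal G$ holds, that $(u,v,i)$ is heavy with label $w$, and that $I(v,i-1)=0$. Then every arc $a=(u,y,i)\in X$ carrying $w$ has $J(a)=1$. Otherwise $a$, the trace of $y$, and the reversed trace of $v$ would form a $u$–$v$ walk of length $2i-1$ using only arcs of $X\setminus F$. Hence $R(u,i)\ge\tau/2$.

By Markov's inequality, the probability that $\mathcal G$ holds and $(u,v,i)$ is heavy is at most $\varepsilon+2\varepsilon/\tau\le3\varepsilon/\tau$. Summing over the $2k$ arcs of $e$ gives $6k\varepsilon/\tau=0.03/k$. Averaging over $X$,
$$\pi_e\le\Pr[X\text{ is not }\varepsilon\text{-fragile}]+0.03/k+\Pr[\neg\mathcal G].$$
The last two terms total at most $1/(32k)$. ∎

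### 4.3 Building a round

A *system* is a random partition of every $\Omega(x,i)$ into $Q$ blocks, as in Section 3. It is *good for $e$* if none of its selections is $(\varepsilon/2)$-fragile for $e$.

**Lemma 8.** If $\pi_e\ge1/(8k)$, then a random system is good for $e$ with probability at least $1/(16k)$.

*Proof.* Apply Lemma 5 to the family of $(\varepsilon/2)$-fragile sets. Since $\lambda^k\ge2$, its error term $kNQ\lambda^{-g/2}$ is at most $3km\,n^{-C/2}$. Since $d\ge gk^2$, Chernoff's bound shows that whp $|X(x,i)|\le\lambda d$ for all $(x,i)$.

Assume this size bound. Suppose that $X\setminus F'$ is $(\varepsilon/2)$-fragile with witness $F$, where $|F'(x,i)|\le g$ for all $(x,i)$. Induction on $i$ gives
$$D_{X,F\cup F'}(x,i)\le D_{X\setminus F',F}(x,i)+\frac gd\,(1+\lambda+\dots+\lambda^{i-1}).$$
The last term is at most $3k/K\le\varepsilon/2$. So $X$ is $\varepsilon$-fragile, with witness $F\cup F'$.

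By Lemma 7, $X$ is $\varepsilon$-fragile with probability at most $1-3/(32k)$. The two error probabilities above total less than $1/(32k)$. ∎

To build the round, run $g$ independent trials and *certify* each edge accepted at least $3g/(16k)$ times. Then draw $g$ independent systems.

By Chernoff's bound, whp every edge with $\pi_e\ge1/(4k)$ is certified, and every certified edge has $\pi_e\ge1/(8k)$. Together with Lemmas 6 and 8, and Chernoff's bound for the block sizes, this shows that whp:

- **(G1)** At least $m/(4k)$ edges are certified.
- **(G2)** Every block has at most $\lambda b$ arcs.
- **(G3)** For every certified edge, one of the systems is good.

The round is responsible for the certified edges. We check (G1) and (G2). If either fails, we output all $m$ edges and start no further round, so the time bounds always hold. No further randomness is used.

### 4.4 Handling deletions

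Each arc $a$ has a counter $c(a)$, initially $0$. Let
$$\sigma(x,i)=\frac1\Delta\sum_{a\in\Omega(x,i)}c(a),\qquad\sigma(x,0)=0.$$

When an edge is deleted, call the following procedure $K$ times on each of its $2k$ arcs. Step 4 is the rotor-router rule, also known as the Propp machine.

> **Hit$(x,y,i)$**
> 1. Increase $c(x,y,i)$ by one.
> 2. Release the next edge in the adjacency list of $x$, unless the list is exhausted.
> 3. In each system, advance the block schedule of $(x,i)$ by one *tick*.
> 4. If $i<k$, let $z$ be the next neighbor of $x$ in cyclic order, using a separate pointer for each $(x,i)$. Call Hit$(z,x,i+1)$.

Adjacency here always refers to the split graph before any deletions. A deletion causes at most $2k^2K$ calls. After each deletion,
$$c(a)\ge K\ \text{ for all arcs of deleted edges},\qquad c(x,y,i)\ge\sigma(y,i-1)-1\ \text{ for all arcs}.\tag{1}$$
The second inequality holds because the $\Delta\sigma(y,i-1)$ hits at $(y,i-1)$ are forwarded cyclically to at most $\Delta$ neighbors.

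**Block schedule.** In each system, each pair $(x,i)$ has a *current* block, initially arbitrary, whose edges are in the output. The *weight* of a block is the sum of its counters, and weights are kept in a heap. Ticks are grouped into periods of length $4b$.

- At the start of a period, choose a block of minimum weight.
- During the first $2b$ ticks, add its edges to the output, one per tick. It then becomes current.
- During the last $2b$ ticks, remove the edges of the previous current block, one per tick.

By (G2) there are enough ticks. Additions and removals use reference counts.

When a block is chosen, its weight is at most the average $\Delta\sigma(x,i)/Q=b\sigma(x,i)$. It ceases to be current within $6b$ ticks. Therefore, at all times,
$$\text{the current block of }(x,i)\text{ has weight at most }b\,\sigma(x,i)+6b.\tag{2}$$

**Lemma 9.** Assume (G2) and (G3). After any sequence of deletions, every certified, unreleased edge $uv$ is served by the undeleted output edges.

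*Proof.* Fix a set of faulty edges of maximum degree at most $f$. Let $F$ consist of the arcs of all deleted or faulty edges. Let $Y$ be the selection of current blocks in a system that is good for $uv$. We claim that for all $(x,i)$,
$$K\,D_{Y,F}(x,i)\le\lambda^{2i}\big(\sigma(x,i)+8i\big).\tag{3}$$

This is trivial for $i=0$. Let $i\ge1$. At most $f$ arcs of $Y(x,i)$ belong to faulty edges, and they contribute at most $fK/d\le1$ to the left side. For any other arc $a$, inequality (1) and induction show that $K$ times its summand in the definition of damage is at most $\lambda^{2i-2}(c(a)+8i-7)$. Using (2), (G2) and $b=\lambda d$,
$$K\,D_{Y,F}(x,i)\le1+\frac{\lambda^{2i-2}}d\Big(b\sigma(x,i)+6b+\lambda b(8i-7)\Big)\le\lambda^{2i}\big(\sigma(x,i)+8i\big).$$
This proves (3).

Since $uv$ is unreleased, each of $u$ and $v$ has received fewer than $\Delta$ hits. So $\sigma(u,i),\sigma(v,i)<1$ for all $i$. As $\lambda^{2k}<8$, (3) bounds the damage at $u$ and $v$ by $72k/K\le\varepsilon/2$ on every level.

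But $Y$ is not $(\varepsilon/2)$-fragile. So the edges underlying $Y\setminus F$ contain a $u$–$v$ path of length at most $2k-1$. These edges are in the output, undeleted and not faulty. ∎

### 4.5 Accounting

By (G1), after $O(k\log n)$ rounds fewer than $8knb$ edges remain, and we output all of them. A deletion is passed to every round that contains the edge.

Each round is built in $\tilde O(m)$ time. It outputs at most two blocks per system and pair $(x,i)$, which is $O(gkNb)=\tilde O(f\rho n)$ edges. It handles a deletion in $O(k^2Kg\log n)=\tilde O(\rho)$ time.

This is the required structure, and Lemma 3 proves Theorem 1. The structure's initial output gives the static $\tilde O(m)$-time construction. ∎

## 5. Deterministic algorithms

Notation in this section is independent of Section 4.

### 5.1 Matching one digit at a time

The following construction iterates the vertex-grouping idea of the 3-spanner in [6], which is due to Grossman and Parter. The iteration resembles Blum–Kalai–Wasserman elimination and prefix routing.

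**Lemma 10.** Let $r\ge1$ be an integer and $B=\lceil n^{1/r}\rceil$. Consider a fully dynamic multigraph with $n'\le n$ vertices and at most $n^2$ edges. One can deterministically maintain a $(2r)^{2r}$-spanner with at most $2^rBn'$ edges, in worst-case update time $2^{O(r)}n^{1/r}\log n$.

*Proof.* Name the vertices by distinct strings of $r$ digits in base $B$. Let $D=\lceil n^{1/r^2}\rceil$. We maintain *links* at levels $0,\dots,r$. A level-$j$ link is a directed walk of length $2^j$ whose ends agree in their first $j$ digits. The level-$0$ links are the edges, oriented arbitrarily.

For $j<r$, put each level-$j$ link from $x$ to $y$ into the bucket indexed by $x$ and digit $j+1$ of $y$. Store each nonempty bucket as a $D$-ary tree filled level by level, like the array of a heap.

- The edges of the root link go into the spanner $H$.
- Each other link, from $x$ to $y$, has a parent link from $x$ to some $y'$. Reverse the first and append the second. The result is a level-$(j+1)$ link from $y$ to $y'$.

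*Size.* Each level has at most $Bn'$ buckets, so $|H|\le\sum_{j<r}2^jBn'\le2^rBn'$.

*Stretch.* No level has more links than the previous one. So each bucket has at most $n^2$ links, and its tree has depth at most $h=2r^2$.

Let $s_j$ be the largest $H$-distance between the ends of a level-$j$ link, or $0$ if there is none. The ends of a level-$r$ link coincide, so $s_r=0$. To join the ends of a level-$j$ link, traverse the root link of its bucket. Then cross at most $h$ level-$(j+1)$ links, one for each step down the tree. Thus $s_j\le2^j+hs_{j+1}$, and
$$s_0\le\sum_{j<r}(2h)^j\le(2r)^{2r}.$$

*Updates.* Insert a link at the next free position of its bucket. Delete a link by moving the last link into its position. Either operation causes at most $2D+3$ insertions and deletions at the next level. Each link operation takes $O(2^r\log n)$ time using search trees and reference counts. The total time is $O((2D+3)^r2^r\log n)=2^{O(r)}n^{1/r}\log n$. ∎

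### 5.2 Proof of Theorem 2(a)

Decreasing $\delta$ to a small absolute constant if necessary, we may assume that the quantities $n^{O(\delta)}$ below are at most $n$. Put $r=\lceil1/\delta\rceil$, $B=\lceil n^{1/r}\rceil$ and $\Delta=2^{r+1}B$. Since $\delta\ge1/\sqrt{\log n}$, both $\Delta$ and the update time of Lemma 10 are $n^{O(\delta)}$.

Use Lemma 10 to maintain a $(2r)^{2r}$-spanner $G'$ of $G$ with at most $\Delta n/2$ edges. We feed the changes of $G'$, deletions first, to the algorithm of Lemma 3. It remains to give a structure for graphs with at most $\Delta n/2$ edges. It combines ball growing [2] with contraction of small trees, a device also used for short cycle decompositions by Liu, Sachdeva and Yu.

**Building.** Split the non-isolated vertices into at most $2n$ nodes of degree at most $\Delta$. While a node remains, grow BFS balls $B_0\subseteq B_1\subseteq\cdots$ around it among the remaining nodes. Stop at the first of these events.

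1. The search has found $\Delta$ nodes. Call them a *core*, keep their BFS tree, and remove them.
2. A completed ball satisfies $|B_{j+1}|\le(2n)^{1/k}|B_j|$. Keep the BFS tree of $B_{j+1}$, called a *small tree*, and remove $B_j$.

One of the events occurs by depth $k$, since otherwise $|B_k|>2n$. The small trees have $O(n^{1+1/k})$ edges in total. They are edge-disjoint, because every edge of a small tree loses an endpoint when $B_j$ is removed.

Next, attach each non-core node that is adjacent to a core to one such core, by a single edge. This gives at most $2n/\Delta$ disjoint *cluster trees*. Each has depth at most $k+1$ and $O(\Delta^2)$ nodes.

An edge with an end in a core has both ends in cluster trees. Any other edge has both ends in one small tree, namely the tree built when its first end was removed.

Contract the cluster trees, and apply Lemma 10 to the multigraph of edges joining distinct clusters. Its spanner has at most $2^rB\cdot2n/\Delta=n$ edges. Output these edges together with all small trees and cluster trees. Building takes $n^{O(\delta)}$ time per edge.

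**Deletions.** Delete the edge from the contracted multigraph, if it is there. The edge lies in at most two trees. For each of them, release all $O(\Delta^3)$ edges incident to its nodes. If it is a cluster tree, also delete those edges from the contracted multigraph. This takes $n^{O(\delta)}$ time.

**Correctness.** Consider an edge that is neither deleted nor released. Either both its ends lie in one intact tree, or it belongs to the contracted multigraph. In the latter case, that multigraph's spanner has a path of at most $(2r)^{2r}$ edges between its ends. The path visits only intact clusters, and each can be crossed in at most $2k+2$ steps. In either case the edge is served with stretch $O(k(2r)^{2r})$.

We have an $(O(n^{1+1/k}),n^{O(\delta)},n^{O(\delta)})$-structure. Lemma 3 maintains a spanner of $G'$ with $O(n^{1+1/k}\log n)$ edges. Its stretch in $G$ is $O(k(2r)^{4r})=k(1/\delta)^{O(1/\delta)}$. Each update of $G$ causes $n^{O(\delta)}$ updates of $G'$, and each of those takes $n^{O(\delta)}$ time. ∎

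### 5.3 Proof of Theorem 2(b)

We use the following theorem of Haeupler, Long and Saranurak [9].

> For every constant $\delta\in(0,1)$ there is a deterministic fully dynamic distance oracle with approximation factor $2^{\mathrm{poly}(1/\delta)}$. It is initialized on an empty $n$-vertex graph in $n^{1+O(\delta)}$ time, and it handles updates and queries in $n^{O(\delta)}$ time. It reports a corresponding path in at most $n^{O(\delta)}$ time per path edge.

Thus, for some $\ell=O(k)$, a query either returns a path of at most $\ell$ edges or certifies that the distance exceeds $2k$. We also use the standard fact that a graph of girth greater than $2k$ has at most $2n^{1+1/k}$ edges. The construction combines greedy embedding by an oracle, as in [10], with bundles of interchangeable paths, as in [8].

**Building.** We again work in rounds. Let $M=5n^{1+1/k}$. If the number of edges $m$ is below $2M\ell$, output all of them and stop. Otherwise put
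$$t=\lfloor m/(2M\ell)\rfloor,\qquad c=\lceil m\ell/n\rceil.$$
Maintain one oracle on a *pool*, initially containing all edges, and another on a *skeleton*, initially empty. While the pool is nonempty, remove an edge $e$ from it and do the following.

1. Query the ends of $e$ in the skeleton. If a path is returned, make $e$ a *client* of every edge on it. Remove from the skeleton any edge that now has $c$ clients.
2. Otherwise, repeatedly query the ends of $e$ in the pool, removing each returned path from the pool. If $t$ paths are found, stop, call them the *bundle* of $e$, and insert $e$ into the skeleton. If a query fails first, call $e$ *isolated*.

The isolated edges have girth greater than $2k$: when the earliest edge of a cycle became isolated, the other edges of the cycle were still in the pool. The final skeleton also has girth greater than $2k$, as one sees from the latest edge of a cycle. At most $m\ell/c\le n$ edges ever leave the skeleton.

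Step 2 is therefore executed at most $M$ times. The paths it removes contain at most $Mt\ell\le m/2$ edges, and these edges go to the next round. So there are $O(\log n)$ rounds, and building takes $n^{O(\delta)}$ time per edge.

The output of a round consists of every edge $e$ processed in Step 2, together with one intact path from each bundle that still has one. This is $O(M\ell)$ edges.

**Deletions.** In each round, a deletion destroys at most one bundle path. When this happens, replace the bundle's output path if necessary. Also release the next $\lceil c/t\rceil=O(\ell^2n^{1/k})$ clients of the edge that owns the bundle.

By the time a bundle has no intact path, all of its owner's clients have been released. So for an unreleased client, each of the at most $\ell$ edges on its skeleton path is represented by an intact output path of length at most $\ell$. The client is served with stretch $\ell^2=O(k^2)$.

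This is an $(\tilde O(n^{1+1/k}),n^{O(\delta)},\tilde O(n^{1/k}))$-structure. Since $1/k\le\delta$, Lemma 3 proves Theorem 2(b). ∎
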